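# Almost all f-vectors of 3-spheres are not f-vectors of 4-polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brinkmann and Ziegler found six f-vectors of strongly regular 3-spheres that are not f-vectors of convex 4-polytopes. We show that almost all f-vectors of 3-spheres have this property. There are $N^{7/2-o(1)}$ f-vectors of 3-spheres with $f_0+f_3\le N$, and the proportion of them that belong to polytopes is at most $N^{-1/6+o(1)}$. The main step is a construction of 3-spheres of fatness $N^{1/2-o(1)}$. The exponent $1/2$ is optimal; the previous record was $1/12$. We also show that for every $d\ge4$, infinitely many flag vectors of $(d-1)$-spheres are not flag vectors of $d$-polytopes. No computer calculation is used.

## 1. Introduction

A finite regular CW complex is *strongly regular* if any two closed cells intersect in a closed cell, possibly empty. Throughout, a *sphere* is a strongly regular CW sphere. The boundary complex of a convex $d$-polytope is a $(d-1)$-sphere.

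We write $f_i$ for the number of $i$-cells and $f_{ij}$ for the number of incident pairs of an $i$-cell and a $j$-cell. The *flag vector* counts chains of cells with each prescribed set of dimensions. The *fatness* of a 3-sphere other than the boundary of a simplex is $(f_1+f_2-20)/(f_0+f_3-10)$. Logarithms are natural unless a base is shown.

### Previous results

- Brinkmann and Ziegler [5] proved by computer enumeration that 3-spheres and 4-polytopes have different sets of f-vectors. They found six vectors in the difference: five with $f_0+f_3\le22$, and $(12,40,40,12)$. They asked for infinitely many examples.
- The same authors [4] had earlier separated the sets of flag vectors for $d=4$, and Firsching [10] found three further such flag vectors. In [4] it is suggested that the sets of flag vectors differ for all $d>4$ as well.
- Eppstein, Kuperberg and Ziegler [9] constructed 3-spheres with $\Theta(N)$ vertices and facets and fatness $\Omega(N^{1/12})$. Hinman [11], who constructs shellable spheres of inverse-Ackermann fatness, cites this construction as the state of the art.

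To my knowledge, no infinite family of non-polytopal f-vectors of 3-spheres was known, and no separation of flag vectors for any $d\ge5$.

### New results

**Theorem 1.** *There is an $n_0$ with the following property. Let $(f_0,f_1,f_2,f_3)\in\mathbb Z^4$ satisfy $f_0-f_1+f_2-f_3=0$ and $n:=\min(f_0,f_3)\ge n_0$. If*
$$3(f_0+f_3)\;\le\; f_1+f_2\;\le\; n^{3/2}e^{-20\sqrt{\log n}},$$
*then it is the f-vector of a 3-sphere.*

This range goes beyond a known upper bound for polytopes, which leads to the following.

**Theorem 2.**

*(a) The number of f-vectors of 3-spheres with $f_0+f_3\le N$ is $N^{7/2-o(1)}$. The proportion of them that are f-vectors of 4-polytopes is at most $N^{-1/6+o(1)}$.*

*(b) There is a constant $C$ such that for all integers $n\ge n_0$ and $Cn^{4/3}\le m\le\frac12n^{3/2}e^{-20\sqrt{\log n}}$, the vector $(n,m,m,n)$ is the f-vector of a 3-sphere but of no 4-polytope.*

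*(c) The maximum fatness of a 3-sphere with $f_0+f_3\le N$ is $N^{1/2-o(1)}$.*

**Theorem 3.** *For every $d\ge4$, infinitely many flag vectors of $(d-1)$-spheres are not flag vectors of $d$-polytopes.*

We do not decide whether the f-vector *cones* of 3-spheres and 4-polytopes differ, nor whether the sets of f-vectors differ for $d\ge5$.

### Method and quoted results

As in [9], we stack prisms over the faces of a surface of large genus. Our surface is far from strongly regular. We obtain strong regularity by shifting neighbouring stacks vertically against each other, following an arithmetic pattern (Sections 2 and 3). The resulting 3-manifold has a small boundary, and we complete it to $S^3$ with few extra cells (Sections 4 and 5). Sections 6–8 deduce the theorems.

We use standard PL topology [14]: collars, product neighbourhoods of orientable surfaces in $S^3$, regular neighbourhoods, connected sums and dual complexes. Every triangulated 3-manifold is PL. In particular, every 3-sphere has a dual 3-sphere with the reversed f-vector. We also quote three results.

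- **(ES)** Edelsbrunner and Sharir's incidence theorem [7], applied to vertices and facet hyperplanes: every 4-polytope satisfies $f_{03}=O\big((f_0f_3)^{2/3}+f_0+f_3\big)$.
- **(BL)** A case of the Billera–Lee theorem [3]: for integers $v\ge5$ and $4v-10\le e\le\binom v2$, there is a simplicial 4-polytope with $v$ vertices, $e$ edges and $e-v$ facets.
- **(Cut)** The cutting lemma of Chazelle and Friedman [6], [13, §6.5]: given $N$ hyperplanes in $\mathbb R^d$ and $1<r\le N$, one can subdivide $\mathbb R^d$ into $O_d(r^d)$ possibly unbounded simplices, so that the interior of each meets at most $N/r$ of the hyperplanes.

## 2. An arithmetic lemma

We combine the parabola, which is a Sidon set, with Behrend's construction [2]. Combinations of this kind appear in Ruzsa [15].

**Lemma 4 (Behrend).** *For each integer $D\ge1$ there is a map $\chi:\{0,\dots,2^{D^2}-1\}\to\mathbb F_2^{4D}$ such that $x+z=2y$ and $\chi(x)=\chi(y)=\chi(z)$ imply $x=y=z$.*

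*Proof.* Write $x$ with $D$ digits $x_l$ in base $2^D$. Record which digits are less than $2^{D-1}$, and record $\sum x_l^2$. There are at most $D2^{3D}\le2^{4D}$ possible records. Let $\chi$ encode the record injectively.

If $x,y,z$ have the same record, then $|x_l+z_l-2y_l|<2^D$ for all $l$. So $x+z=2y$ forces $x_l+z_l=2y_l$ for all $l$, starting from the lowest digit. The three digit vectors have the same Euclidean norm, so they coincide. ∎

Fix a prime $p=2k+1\ge7$ and put
$$D=\lceil\sqrt{\log_2p}\,\rceil,\qquad A=(\mathbb F_2^{4D})^3,\qquad \Gamma=\mathbb F_p\times A,\qquad M=p^2|A|.$$
Since $144\log2<100$,
$$p^2\le M\le2^{12}p^2e^{10\sqrt{\log p}}.\tag{1}$$
For $0\le i\le k$ define $S_i=(i^2,c_i)\in\Gamma$, where
$$c_i=\begin{cases}(\chi(i),0,0)& i\text{ even},\\ (0,\chi(i-1),\chi(i+1))& i\text{ odd}.\end{cases}$$
For $1\le u\le k$ put $s_u=S_u-S_{u-1}$.

**Lemma 5.** *Fix $1\le\ell<p$. The elements*
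$$\ell s_u\quad(1\le u\le k),\qquad S_{i+\ell}-S_i\quad(0\le i\le k-\ell)$$
*are nonzero. They are pairwise distinct, apart from the identities $s_u=S_u-S_{u-1}$ when $\ell=1$.*

*Proof.* The first coordinates are $\ell(2u-1)$ and $\ell(2i+\ell)$. The integers $2u-1$ and $2i+\ell$ lie in $[1,p-2]$. So all the elements are nonzero, and the only possible coincidence is $\ell s_u=S_j-S_i$ with $j=i+\ell$ and $i+j=2u-1$.

In that case $\ell$ is odd, so $c_i+c_j=c_{u-1}+c_u$. Let $e$ be the even and $o$ the odd member of $\{u-1,u\}$. The even and odd members of $\{i,j\}$ are then $e+h$ and $o-h$ for some integer $h$. Comparing the three components gives
$$\chi(e+h)=\chi(e),\qquad\chi(o-h\pm1)=\chi(o\pm1).$$
Choosing the sign with $o\pm1=e$, we get $\chi(e-h)=\chi(e)$. By Lemma 4, $h=0$. Thus $(i,j)=(u-1,u)$. ∎

## 3. A fat 3-manifold with small boundary

### The surface

Let $P$ be a convex $p$-gon with corners $w_0,b_1,w_1,\dots,b_k,w_k$ in cyclic order. Put $\alpha_u=[w_{u-1},b_u]$ and $\beta_u=[b_u,w_u]$. Let $\gamma_u:\alpha_u\to\beta_u$ be the affine map with $w_{u-1}\mapsto w_u$ and $b_u\mapsto b_u$.

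Let $\Gamma^*=(\mathbb F_p\setminus\{0\})\times A$, and take a copy $P_x$ of $P$ for each $x\in\Gamma^*$. Whenever $x$ and $x+s_u$ both lie in $\Gamma^*$, glue the side $\alpha_u$ of $P_x$ to the side $\beta_u$ of $P_{x+s_u}$ by $\gamma_u$. Call the result $\Sigma$. There are $(p-1)|A|$ polygons, $k(p-2)|A|$ glued pairs of sides, and $2(p-1)|A|$ unglued sides.

For $z$ on a glued side $\alpha_u$ of $P_x$, call $\gamma_u(z)\in P_{x+s_u}$ the *successor* of $z$. The sides $\alpha_u$ are pairwise disjoint, and so are the sides $\beta_u$. Hence every point has at most one successor and at most one predecessor. A chain of $\ell\ge2$ successive steps consists of corners, and is of one of two types:

- from $b_u\in P_x$ to $b_u\in P_{x+\ell s_u}$;
- from $w_i\in P_x$ to $w_{i+\ell}\in P_{x+S_{i+\ell}-S_i}$.

In both cases $\ell<p$. For the first type this holds because the chain avoids the first coordinate $0$. By Lemma 5, no chain visits a polygon twice.

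It follows that each $P_x$ embeds in $\Sigma$, and that each vertex of $\Sigma$ has a half-disc neighbourhood. The gluings reverse the boundary orientations. So $\Sigma$ is a compact orientable surface, not necessarily connected, with a regular cell structure whose vertices all lie on $\partial\Sigma$.

### The shifted stacks

Fix an integer $T$ with $6\le T\le p$. Divide each *stack* $P_x\times[0,T]$ into the prisms $P_x\times[t,t+1]$, $t=0,\dots,T-1$. For every glued pair of sides make the identification
$$(z,t)\in P_x\times[0,T]\quad\sim\quad(\gamma_u(z),t+3)\in P_{x+s_u}\times[0,T]$$
for all $z\in\alpha_u$ and all real $t\in[0,T-3]$. Call the resulting cell complex $H$. It projects onto $\Sigma$. Each stack embeds in $H$, so $H$ is regular.

**Lemma 6.** *$H$ is strongly regular.*

*Proof.* It suffices to show that any two prisms meet in a common face, possibly empty. This is clear within one stack. So consider $P_x\times[t,t+1]$ and $P_y\times[t',t'+1]$ with $x\ne y$.

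The heights of two identified points differ by three times the signed number of steps between them. The interval $[t'-t-1,\,t'-t+1]$ contains exactly one multiple of three, say $3\ell$. Exchanging the prisms if necessary, assume $\ell\ge0$. If $\ell=0$, the prisms are disjoint.

Otherwise let $F$ be the set of points of $P_x$ whose $\ell$-th successor exists and lies in $P_y$. By Lemma 5 and the description of chains above, $F$ is empty, a single side $\alpha_u$ (if $\ell=1$), or a single corner (if $\ell\ge2$). In the coordinates of the first stack, the prisms intersect in
$$F\times\big([t,t+1]\cap[t'-3\ell,\;t'+1-3\ell]\big).$$
All these points are indeed identified, because the intermediate heights along a chain lie between the first height and the last. This set is a face of both prisms. ∎

**Lemma 7.** *$H$ is a compact 3-manifold with boundary. Its interior consists of the points $(z,t)$ such that either*

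- *$z$ is interior to some $P_x$ and $0<t<T$, or*
- *$z$ is in the relative interior of a glued side $\alpha_u$ and $0<t<T-3$.*

*The complex $\partial H$ has $O(M)$ cells, and*
$$f_0(H)=O(M),\qquad f_3(H)\le M,\qquad f_2(H)=\tfrac12TM+O(M).$$

*Proof.* Over the interior of a polygon or of an unglued side, $H$ is locally a product with $[0,T]$. Over the interior of a glued side, it is locally the product of an open interval with the planar region
$$\big((-1,0]\times[0,T]\big)\cup\big([0,1)\times[-3,T-3]\big).$$
The topological claims are clear at such points.

A vertex of $\Sigma$ has a half-disc neighbourhood divided into sectors $U_0,\dots,U_q$, listed in successor order. Use $t-3j$ as the height coordinate over $U_j$. The part of $H$ over the half-disc becomes
$$\bigcup_jU_j\times[-3j,\;T-3j]\subset\mathbb R^3.$$
Consider the point at height $h$ on the common axis. The indices $j$ with $h\in[-3j,T-3j]$ are consecutive. Each contributes a spherical lune to the link of the point, except that the first and last may contribute only half a lune. Since $T\ge6$, two half-lunes are never consecutive. So the link is a disc, and the point is a manifold boundary point.

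Thus $\partial H$ is the union of

- the tops and bottoms of the stacks,
- the strips $\alpha_u\times[T-3,T]$ and $\beta_u\times[0,3]$ over glued sides, and
- the strips $e\times[0,T]$ over unglued sides $e$.

These consist of $2(p-1)|A|$ polygons with $p$ sides and $6k(p-2)|A|+2T(p-1)|A|$ squares. Since $T\le p$, the boundary has $O(M)$ cells. It contains every vertex of $H$.

Finally, $f_3(H)=T(p-1)|A|\le M$, and the number of interior 2-cells is
$$(T-1)(p-1)|A|+(T-3)k(p-2)|A|=\tfrac12TM+O(M).\qquad∎$$

## 4. Embedding the surface in a small triangulation of $S^3$

The next lemma is a version for surfaces of three-page book embeddings of graphs with logarithmically many spine crossings per edge; compare Enomoto and Miyauchi [8].

**Lemma 8.** *There are a simplicial triangulation $K$ of $S^3$ with $O(M\log M)$ simplices and an embedding $\Sigma\subset S^3$ such that every closed cell of $\Sigma$ is a subcomplex of $K$, and every edge of $\Sigma$ consists of $O(1)$ edges of $K$.*

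*Proof.* Let $m\le M$ be the total number of sides of the polygons $P_x$. Cut off all corners of the polygons, compatibly with the gluing. This gives a surface $R$ in which each vertex $v$ of $\Sigma$ is replaced by a boundary arc $J_v$. Call the remains of the original sides *long sides*. We first embed $R$.

*Step 1: the book.* Take an oriented unknotted circle $Z\subset S^3$ and three discs $\Pi_0,\Pi_1,\Pi_2$ (the *pages*) that are bounded by $Z$ and divide $S^3$ into three balls. Subdivide $Z$ into $O(m\log m)$ edges, as many as are needed below. Model each page as a convex polygon with boundary $Z$. Call every third edge of $Z$ a *slot*. In any page, the convex hull of a set of slots meets $Z$ in exactly those slots.

Assign the first $m$ slots to the long sides, polygon by polygon and in cyclic order. Realize each truncated polygon as the convex hull of its slots in $\Pi_0$. These hulls are disjoint.

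*Step 2: routing the gluings by radix sort.* Let $B_0$ be the set of the $m'$ slots whose sides are to be glued. Label them $0,\dots,m'-1$ so that partners receive labels $2i$ and $2i+1$. Put $r=\lceil\log_2m\rceil$. Let $B_1,\dots,B_{2r}$ be successive further blocks of $m'$ slots each.

For $j=1,\dots,r$, label these blocks as follows. The sequence of labels on $B_{2j}$ is obtained from that on $B_{2j-2}$ by sorting stably on the $j$-th least significant bit. The sequence on $B_{2j-1}$ is the reverse of that on $B_{2j}$. The labels on $B_{2r}$ are then in increasing order.

Now join pairs of slots by their convex hulls, which are quadrilaterals:

- Join equal labels of $B_{2j-2}$ and $B_{2j-1}$, in $\Pi_1$ if the $j$-th bit is $0$ and in $\Pi_2$ if it is $1$.
- Join equal labels of $B_{2j-1}$ and $B_{2j}$ in $\Pi_0$.
- Join the labels $2i$ and $2i+1$ of $B_{2r}$ in $\Pi_1$.

Within one page, the quadrilaterals between two given blocks are nested. Different families of regions in the same page occupy disjoint intervals of $Z$. So all regions within a page are disjoint.

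Each pair of partner sides is now connected by a band of $4r+1$ quadrilaterals, and these bands are pairwise disjoint. Each quadrilateral matches its two slots with opposite directions along $Z$. As $4r+1$ is odd, the band realizes the required orientation-reversing gluing. Absorb each band into one of its two polygons. This gives an embedding of $R$ in which every long side is a single slot.

*Step 3: triangulating.* Triangulate each page by diagonals, respecting all the regions. Decompose each of the three balls as a cone over its boundary. This is a regular cell structure on $S^3$ with $O(m\log m)$ cells, all of them simplices. Its barycentric subdivision is a simplicial complex in which $\bigcup_vJ_v$ is an induced subcomplex.

*Step 4: restoring the corners.* Subdivide barycentrically once more, and let $N_v$ be the simplicial neighbourhood of $J_v$. The $N_v$ are pairwise disjoint regular neighbourhoods of arcs, hence 3-balls. Each $N_v$ meets each cell $F$ of $R$ in a regular neighbourhood of $F\cap J_v$ in $F$. Therefore the closure of $R\setminus\bigcup_vN_v$ is another copy of $R$, with the arc $R\cap\partial N_v$ in place of $J_v$.

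Retriangulate each $N_v$ as a cone over $\partial N_v$ with a new apex $v$. Add to the new copy of $R$ the cone over each arc $R\cap\partial N_v$. This restores the corners and gives the required $K$ and $\Sigma$. Each edge of $\Sigma$ arises from one slot by two barycentric subdivisions and replacement of its two end edges. ∎

## 5. Completing $H$ to a sphere

**Proposition 9.** *For every prime $p\ge7$ and every integer $6\le T\le p$, there is a 3-sphere $X=X_{p,T}$ with a tetrahedral facet such that*
$$f_0(X)+f_3(X)=O(M\log M),\qquad f_1(X)=\tfrac12TM+O(M\log M).$$
*The implied constants are absolute.*

*Proof.* *Step 1: cutting $S^3$ open.* Take $\Sigma\subset S^3$ and $K$ from Lemma 8. As $\Sigma$ is orientable, it extends to an embedded product $\Sigma\times[-2,2]$ with $\Sigma=\Sigma\times\{0\}$. Choose a continuous $\rho:\Sigma\to[0,1]$ whose zero set is $\partial\Sigma$. Put
$$L=\{(z,r):|r|<\rho(z)\},\qquad W=S^3\setminus L.$$
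For a closed cell $F$ of $\Sigma$, let $F_\pm=\{(z,\pm\rho(z)):z\in F\}\subset W$.

The space $W$ is $S^3$ cut open along $\Sigma$. Explicitly, stretch $[\rho(z),2]$ linearly onto $[0,2]$ in each fibre, and do the same on the negative side. This gives a surjection $W\to S^3$ that identifies $(z,\rho(z))$ with $(z,-\rho(z))$ and is otherwise injective. The simplices of $K$ lift to a regular cell structure on $W$. Those lying in $\Sigma$ but not in $\partial\Sigma$ lift twice, and the others once. Each $F_\pm$ is a subcomplex.

*Step 2: a map $\phi:H\to\overline L$.* For $0\le t\le T$ put
$$h_\alpha(t)=\min\Big(\frac t{T-3},1\Big),\qquad h_\beta(t)=\max\Big(\frac{t-3}{T-3},0\Big).$$
Then $h_\alpha(t)=h_\beta(t+3)$ for $0\le t\le T-3$. For a point $z\in P$ that is not a corner, let $d_\alpha(z)$ and $d_\beta(z)$ be its distances to $\bigcup_u\alpha_u$ and $\bigcup_u\beta_u$. Put
$$h(z,t)=\frac{d_\beta(z)h_\alpha(t)+d_\alpha(z)h_\beta(t)}{d_\alpha(z)+d_\beta(z)}\in[0,1].$$
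On each stack define
$$\phi(z,t)=\big(z,\;\rho(z)(2h(z,t)-1)\big),$$
and set $\phi(z,t)=(z,0)$ if $z$ is a corner. This is continuous because $\rho$ vanishes at the corners. It respects the gluing because $h=h_\alpha$ over $\alpha_u$ and $h=h_\beta$ over $\beta_u$. So it defines a continuous map on $H$, with two properties.

**(i)** *$\phi$ maps the interior of $H$ bijectively onto $L$.* For $z$ interior to a polygon, $h(z,\cdot)$ increases strictly from $0$ to $1$ on $[0,T]$; here we use $T\ge6$. For $z$ interior to a glued side $\alpha_u$, it does so on $[0,T-3]$. Now apply Lemma 7.

**(ii)** *Every closed cell of $\partial H$ has the form $F\times J$, with $F$ a face of some $P_x$ and $J$ a point or a unit interval. On this cell, $\phi$ is the projection onto $F_+$ or onto $F_-$.* Indeed, $h=1$ on the tops and on $\alpha_u\times[T-3,T]$. Also $h=0$ on the bottoms and on $\beta_u\times[0,3]$. On unglued sides $\rho=0$.

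*Step 3: the space $X$.* Attach an external collar $\partial H\times[0,2]$ to $H$ along $\partial H\times\{0\}$, and call the result $H^+$. Attach $H^+$ to $W$ by $(y,2)\sim\phi(y)$ for $y\in\partial H$. Call the result $X$.

By the collar theorem there is a homeomorphism $\theta:H^+\to H$ with $\theta(y,2)=y$. The map $\phi\circ\theta$ on $H^+$ and the inclusion on $W$ together define a continuous map $X\to S^3$. It is bijective by (i). Since $X$ is compact, it is a homeomorphism.

*Step 4: the cell structure.* Let $Y\subset X$ be the union of $W$ and the image of $\partial H\times[1,2]$. For a cell $\sigma=F\times J$ of $\partial H$, let $C_\sigma$ be the image of $\sigma\times[1,2]$. By (ii), $C_\sigma\cong F\times\operatorname{cone}(J)$ is a ball. Its boundary is the union of $\sigma\times\{1\}$, the subcomplex $\phi(\sigma)$ of $W$, and the balls $C_\tau$ for the proper faces $\tau$ of $\sigma$. So the cells of $W$, the cells $\sigma\times\{1\}$ and the cells $C_\sigma$ make $Y$ a regular CW complex.

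Let $Y'$ be the barycentric subdivision of $Y$. It is a simplicial complex, and each $\sigma\times\{1\}$ becomes an induced subcomplex of it. Give $X$ the regular cell structure consisting of

- the cells of $H$,
- the *collar cells* $\sigma\times[0,1]$, for the cells $\sigma$ of $\partial H$, and
- the simplices of $Y'$.

In particular $X$ has tetrahedral facets.

*Step 5: strong regularity.* Two cells of $H$ meet in a cell by Lemma 6. So do two simplices of $Y'$, and $H$ is disjoint from $Y'$. A collar cell $\sigma\times[0,1]$ meets a cell $\tau$ of $H$ in the cell $\sigma\cap\tau$. It meets a collar cell $\tau\times[0,1]$ in the cell $(\sigma\cap\tau)\times[0,1]$. It meets a simplex of $Y'$ in a face of that simplex, because $\sigma\times\{1\}$ is induced in $Y'$.

*Step 6: counting.* The simplices of $Y'$ are the chains of cells of $Y$. We count chains by their largest cell.

- Chains ending in a simplex of $W$ number $O(M\log M)$.
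- If $\sigma$ is a vertex, edge or square of $\partial H$, then $C_\sigma$ has $O(1)$ faces, by the last assertion of Lemma 8. Chains ending in such a $C_\sigma$ or $\sigma\times\{1\}$ number $O(M)$ in total.
- If $\sigma$ is the top or bottom of the stack over $P_x$, then $\partial C_\sigma$ consists of one $p$-gon, $p$ polygons of bounded size, and copies of the $t_x$ triangles of $K$ in $P_x$. This gives $O(p+t_x)$ chains. The sum over all $x$ is $O(M\log M)$.

Thus $X$ has $O(M\log M)$ cells outside $H$. The proposition follows from Lemma 7 and Euler's relation $f_1=f_2+f_0-f_3$. ∎

## 6. Proof of Theorem 1

We choose $X_{p,T}$ with roughly the right number of edges, and then correct its f-vector by connected sums.

Suppose a 3-sphere $X$ and a 4-polytope $Q$ each have a tetrahedral facet. Remove the interiors of these two facets and identify their boundaries. The result is again a strongly regular 3-sphere, because two cells from different summands meet in the intersection of two faces of the tetrahedron. This operation increases $(f_0,f_1,f_3)$ by $(f_0(Q)-4,\,f_1(Q)-6,\,f_3(Q)-2)$.

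We use three polytopes, with integer parameters $j,a,i\ge1$ and $0\le g\le\binom a2$.

| $Q$ | $(f_0,f_1,f_3)$ of $Q$ | increase |
|---|---|---|
| twofold pyramid over a $(j+2)$-gon | $(j+4,\ 3j+7,\ j+4)$ | $(j,\ 3j+1,\ j+2)$ |
| simplicial polytope from (BL) | $(a+4,\ 4a+6+g,\ 3a+2+g)$ | $(a,\ 4a+g,\ 3a+g)$ |
| simplex after $i$ vertex truncations | $(3i+5,\ 6i+10,\ i+5)$ | $(3i+1,\ 6i+4,\ i+3)$ |

The first two have at least two tetrahedral facets, and the third has at least one. So we can attach them in this order. The total increase in $(f_0,f_1,f_3)$ is
$$(a+j+3i+1,\quad4a+g+3j+6i+5,\quad3a+g+j+i+5).\tag{2}$$

Now let $(f_0,f_1,f_2,f_3)$ be as in the theorem. By duality we may assume $n=f_0\le f_3$. All $o(\cdot)$ terms below refer to $n\to\infty$ and are uniform in the vector. By Euler's relation, the lower bound in the hypothesis says $f_1\ge2n+f_3$. Hence
$$y:=f_1-f_3-\tfrac{13}8n\qquad\text{satisfies}\qquad0\le y\le n^{3/2}e^{-20\sqrt{\log n}}.$$

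By Bertrand's postulate, choose a prime $p$ with
$$\tfrac12\sqrt n\,e^{-6\sqrt{\log n}}\le p\le\sqrt n\,e^{-6\sqrt{\log n}}.$$
By (1), $M\le2^{12}ne^{-2\sqrt{\log n}}$, so $M\log M=o(n)$. For large $n$ we also have
$$\tfrac12pM\ge\tfrac12p^3\ge\tfrac1{16}n^{3/2}e^{-18\sqrt{\log n}}\ge y.$$
So there is an integer $T\in[6,p]$ with $|\frac12TM-y|\le3M$. The sphere $X=X_{p,T}$ has $f_0(X)+f_3(X)=o(n)$ and $f_1(X)=y+o(n)$.

Put $\delta_l=f_l-f_l(X)$. Then
$$\delta_0=n+o(n),\qquad\delta_3=f_3+o(n),\qquad\delta_1-\delta_3=\tfrac{13}8n+o(n).$$
Define integers
$$\begin{aligned}
i&=\lfloor n/4\rfloor,\\
j&=\delta_1-\delta_3-\delta_0-2i+1=\tfrac18n+o(n),\\
a&=\delta_0-j-3i-1=\tfrac18n+o(n),\\
g&=\delta_3-3a-j-i-5=f_3-\tfrac34n+o(n).
\end{aligned}$$
With these values, (2) equals $(\delta_0,\delta_1,\delta_3)$. Since $n\le f_3\le n^{3/2}$, for large $n$ we have $i,j,a\ge1$ and $0\le g\le\binom a2$. The connected sum therefore has the prescribed $f_0$, $f_1$ and $f_3$. By Euler's relation it also has the prescribed $f_2$. ∎

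## 7. Upper bounds and proof of Theorem 2

Call a $(d-1)$-sphere, or a $d$-polytope, *$\kappa$-sparse* if

- **(S1)** any two distinct non-adjacent vertices lie in at most $d$ common facets, and
- **(S2)** $f_{1,d-1}\le\kappa f_{0,d-1}$.

Every 3-sphere is 3-sparse. For (S1), if two non-adjacent vertices lie in a common facet, then the intersection of all such facets is a cell of dimension at least two. That cell lies in at most two facets. For (S2), the graph of a facet is simple and planar. So a facet with $v$ vertices has at most $3v$ edges and at most $2v$ two-cells. This also shows that every 3-sphere satisfies
$$f_1\le f_{13}\le3f_{03},\qquad f_1+f_2\le5f_{03}.\tag{3}$$

In a $\kappa$-sparse sphere, put $\Delta=4\kappa$. Call a vertex–facet incidence $(v,F)$ *light* if $v$ lies on at most $\Delta$ edges of $F$. By (S2), this number of edges is at most $2\kappa$ on average over all incidences. So at least half of all incidences are light.

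The next lemma counts diagonals of facets, as in Bayer [1].

**Lemma 10.** *In a $\kappa$-sparse $(d-1)$-sphere, the number $I$ of light incidences between a set $V$ of vertices and a set $\mathcal F$ of facets satisfies*
$$I\le(\Delta+1)|\mathcal F|+|V|\sqrt{d|\mathcal F|}.$$

*Proof.* Let $k_F$ be the number of these incidences that involve $F\in\mathcal F$. By strong regularity, an edge with both ends in $F$ lies in $F$. So $F$ contains at least $k_F(k_F-1-\Delta)$ ordered pairs of distinct non-adjacent vertices of $V$. By (S1),
$$\sum_Fk_F(k_F-1-\Delta)\le d|V|^2.$$
By Cauchy–Schwarz, $I^2\le(\Delta+1)|\mathcal F|\,I+d|\mathcal F||V|^2$. This gives the claim. ∎

*Proof of Theorem 2.* Suppose $f_0+f_3\le N$. Combining (3) with Lemma 10 and with (ES), respectively, gives
$$f_1+f_2=O(N^{3/2})\ \text{ for 3-spheres},\qquad f_1+f_2=O(N^{4/3})\ \text{ for 4-polytopes}.\tag{4}$$
Parts (b) and (c) follow from (4) and from Theorem 1 applied to the vectors $(n,m,m,n)$.

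For (a), an f-vector is determined by $f_0$, $f_3$ and $f_1+f_2$. By (4), there are $O(N^{7/2})$ f-vectors of spheres and $O(N^{10/3})$ f-vectors of polytopes with $f_0+f_3\le N$.

Conversely, take any integers $f_0,f_3\in[N/4,N/2]$. Theorem 1 realizes every value of $f_1+f_2$ in its range that has the parity of $f_0+f_3$. This gives $\Omega(N^{7/2}e^{-20\sqrt{\log N}})$ f-vectors of spheres. Since $\frac72-\frac{10}3=\frac16$, part (a) follows. ∎

## 8. Flag vectors in all dimensions

For polytopes, the standard cutting argument of incidence geometry [13, Ch. 4] improves Lemma 10 by a power of $N$.

**Proposition 11.** *A $\kappa$-sparse $d$-polytope with at most $N$ vertices and at most $N$ facets satisfies*
$$f_{0,d-1}=O_{d,\kappa}\big(N^{3/2-1/(4d+2)}\big).$$

*Proof.* Move the hyperplane of each facet $F$ slightly inward, so that it strictly separates the vertices of $F$ from all other vertices. Apply (Cut) to these hyperplanes with $r=N^{1/(2d+1)}$, adding arbitrary hyperplanes if there are fewer than $N$. Assign each vertex to one closed simplex containing it, and let $V_\tau$ be the set assigned to the simplex $\tau$. We bound the light incidences that involve $V_\tau$.

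At most $N/r$ facets have a moved hyperplane meeting the interior of $\tau$. By Lemma 10 they contribute at most
$$(\Delta+1)N/r+|V_\tau|\sqrt{dN/r}.$$

Each remaining facet contains all of $V_\tau$ or none of it. If at most $d$ of them contain $V_\tau$, they contribute at most $d|V_\tau|$. Otherwise the vertices of $V_\tau$ are pairwise adjacent, by (S1). A facet containing $V_\tau$ then has a light incidence with $V_\tau$ only if $|V_\tau|\le\Delta+1$. So in this case the remaining facets contribute at most $(\Delta+1)N$.

Summing over the $O(r^d)$ simplices, the number of light incidences is
$$O\big(r^dN+N^{3/2}r^{-1/2}\big)=O\big(N^{3/2-1/(4d+2)}\big).$$
At least half of all incidences are light, so the claim follows. ∎

For $d=4$ this gives $f_{03}=O(N^{13/9})$. So the statement in the title does not depend on (ES), which only sharpens the exponents in Theorem 2.

*Proof of Theorem 3.* Fix $d\ge4$. For large $n$, Theorem 1 gives a 3-sphere $X$ with f-vector $(n,m,m,n)$, where $m=\lfloor\frac12n^{3/2}e^{-20\sqrt{\log n}}\rfloor$. By (3), $f_{03}(X)\ge n^{3/2-o(1)}$.

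The *pyramid* over a sphere is the cone over it together with one further cell attached along the base. It is a strongly regular sphere of one dimension higher. Let $\widehat X$ be the $(d-4)$-fold pyramid over $X$.

The face lattice of $\widehat X$ consists of the pairs $(G,S)$, ordered componentwise. Here $S$ is a subset of the $d-4$ apices, and $G$ is an element of the face lattice of $X$. We include the empty face, of dimension $-1$, and the top element, of dimension $4$. The pair $(G,S)$ has dimension $\dim G+|S|$. Thus $\widehat X$ has $n+d-4$ vertices and $n+d-4$ facets, and
$$f_{0,d-1}(\widehat X)\ge f_{03}(X)\ge n^{3/2-o(1)}.\tag{5}$$

Suppose a $d$-polytope $Q$ has the same flag vector as $\widehat X$. We show that $Q$ is $4d$-sparse.

*Condition (S2).* The facets of $\widehat X$ are the iterated pyramids over the facets of $X$, and $d-4$ further facets that contain all of $X$. Every edge of $\widehat X$ either lies in $X$ or contains an apex. By (3) and (5),
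$$f_{1,d-1}(\widehat X)\le f_{13}(X)+(d-4)f_1(X)+(d-4)f_{0,d-1}(\widehat X)\le4d\,f_{0,d-1}(\widehat X).$$
The same inequality between $f_{1,d-1}$ and $f_{0,d-1}$ therefore holds for $Q$.

*Condition (S1).* For a face $E$, let $v(E)$ be its number of vertices and $c(E)$ the number of facets containing it. Consider
$$\Psi=\sum_{2\le\dim E\le d-2}\big(v(E)-\dim E-1\big)\big(c(E)-d+\dim E\big).$$
This is a sum of convolutions in the sense of Kalai [12]. Expanding the product shows that $\Psi$ depends only on the flag vector.

For the face $E=(G,S)$ of $\widehat X$ we have $v(E)=v(G)+|S|$ and $c(E)=c(G)+d-4-|S|$, where $v(G)$ and $c(G)$ are computed in $X$. So its summand is
$$\big(v(G)-\dim G-1\big)\big(c(G)-4+\dim G\big).$$
The first factor vanishes if $\dim G\le1$, and the second vanishes if $\dim G\ge2$. Hence $\Psi(Q)=\Psi(\widehat X)=0$.

In a polytope both factors of every summand are nonnegative, so every summand of $\Psi(Q)$ is zero. Thus each face $E$ of $Q$ that is not a simplex lies in exactly $d-\dim E$ facets. (For $\dim E\ge d-1$ this is trivial.) The smallest face containing two non-adjacent vertices is not a simplex, and every facet containing both vertices contains that face. This proves (S1).

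Proposition 11 now gives $f_{0,d-1}(Q)=O_d(n^{3/2-1/(4d+2)})$, which contradicts (5) for large $n$. So for every sufficiently large $n$, the flag vector of $\widehat X$ belongs to no $d$-polytope. Different values of $n$ give different flag vectors. ∎
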